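\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[The Moonshine VOA and its weight two subspace]
{A characterization of the Moonshine vertex operator algebra by its weight two subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B69, 17B68}

\keywords{Moonshine vertex operator algebra, Griess algebra, conformal design,
unitary vertex operator algebra}

\begin{abstract}
Let $V$ be a simple vertex operator algebra of CFT-type with $V_1=0$.
If $V$ is unitary of central charge at most $24$, we prove that
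$\dim V_2\le 196884$, with equality only for the Moonshine vertex operator algebra
$V^\natural$. Without unitarity, we prove that $V\cong V^\natural$ if the central
charge is $24$ and $V_2$ is a conformal $8$-design of dimension greater than one.
We do not assume that $V$ is rational, $C_2$-cofinite or holomorphic.
These properties are deduced, and the uniqueness theorem of Dong, Jiang, Jing and Ren
then identifies $V$.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\bigoplus_{n\ge0}V_n$ be a simple vertex operator algebra (VOA) with
$V_0=\C\vac$ and $V_1=0$. Its weight two subspace $V_2$ is a commutative algebra,
called the Griess algebra of $V$.
The best known example is the Moonshine VOA $V^\natural$, which was obtained in
\cite{FLM} from the Leech lattice VOA $V_\Lambda$ by a $\Z_2$-orbifold construction.
It has central charge $24$ and $\dim V^\natural_2=196884$.

Frenkel, Lepowsky and Meurman conjectured that the $\Z_p$-orbifold constructions on
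$V_\Lambda$ for fixed-point-free isometries of order $p=3,5,7,13$ also give
$V^\natural$. This was proved in \cite{CLS} for $p=3$ and by Abe, Lam and Yamada
\cite{ALY} for all four primes. Carnahan \cite{Carnahan} extended it to all cyclic
orbifolds of $V_\Lambda$ without weight one vectors.
A broader conjecture in \cite{FLM} says that $V^\natural$ is the only VOA of central
charge $24$ with $V_1=0$ which has no irreducible module but itself.
For rational and $C_2$-cofinite VOAs this was proved when $V_2\cong V_2^\natural$ as
algebras \cite{DGL}, when $V$ is framed \cite{LY}, and when $V$ has two mutually
orthogonal Ising vectors \cite[Theorem A.1]{ALY}; see \cite{CC} for an approach
through partition functions of all genera.
Very recently Dong, Jiang, Jing and Ren \cite{DJJR} showed that such Ising vectors
always exist. Thus $V^\natural$ is the only rational, $C_2$-cofinite, holomorphic VOA
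of central charge $24$ with $V_1=0$.

In this paper, we replace these three hypotheses by a condition on $V_2$.
We prove that a VOA $V$ as above of central charge $24$ is isomorphic to $V^\natural$
if and only if $\dim V_2>1$ and $V_2$ is a conformal $8$-design
(Theorem \ref{thm:design}). The design condition amounts to one relation in $V_8$.
It follows from the hypotheses of \cite{DJJR} by Zhu's theorem, so our statement
contains the uniqueness theorem of \cite{DJJR}, and with it the identifications of
orbifolds in \cite{ALY, Carnahan}.
Matsuo \cite{Matsuo} and H\"ohn \cite{Hoehn} found that this condition leads to the
numbers $24$ and $196884$, but did not determine the VOA.

For unitary VOAs, the dimension of $V_2$ is enough. We prove that
\[
\dim V_2\le 196884
\]
if $V$ is unitary of central charge at most $24$, and that equality holds only for
$V\cong V^\natural$ (Theorem \ref{thm:unitary}). In particular, $V^\natural$ is the
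only unitary VOA of central charge $24$ with character $j-744$.
This is an analogue of the kissing number bound $196560$ in dimension $24$
\cite{Levenshtein, OS} and of the uniqueness of the configuration attaining it
\cite{BS}.

Our tools are Matsuo's Casimir vectors $\kappa_n\in V_n$.
If they lie in the Virasoro subVOA, then their zero modes can be computed in two ways.
Comparisons of this kind were used in \cite{Matsuo, Hoehn, Tuite} to restrict
dimensions and conformal weights. We apply them to vectors orthogonal to $C_2(V)$ and
to the two lowest levels of an admissible module. This shows that $V$ is
$C_2$-cofinite, rational and holomorphic.
In the unitary case, the same comparison expresses the gap in our bound as a sum of
squares, which vanishes only if $\kappa_6$ lies in the Virasoro subVOA.

The theorem of \cite{DJJR} is used in the last step of both characterizations, and we
do not give a new proof of it. Theorems \ref{thm:regular} and \ref{thm:bound} are
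independent of it. We also do not settle the conjecture of \cite{FLM} in its original
form, which has no finiteness hypothesis; see Remark \ref{rmk:open}.

Section \ref{sec:prelim} collects known facts on Casimir vectors and trace functions.
The zero modes of the Casimir vectors are computed in Section \ref{sec:zero}.
The two characterizations are proved in Sections \ref{sec:design} and
\ref{sec:unitary}. Some inner products needed in Section \ref{sec:unitary} are
calculated in Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Unless otherwise stated, $V$ is a simple VOA of CFT-type with $V_1=0$ and real
central charge $c\ge1$. We write $Y(v,z)=\sum_n v_nz^{-n-1}$.
The zero mode $o(v)$ is $v_{n-1}$ for $v\in V_n$, extended linearly.
For $a\in V_2$ we put $a(m)=a_{m+1}$, so that $L(m)=\omega(m)$.
A vector of a weak module is called \emph{primary} if it is killed by $L(m)$ for all
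$m\ge1$.

By \cite{Li}, $V$ has a unique invariant bilinear form with $(\vac|\vac)=1$.
It is symmetric and nondegenerate, and $a(-m)$ is the adjoint of $a(m)$ for
$a\in V_2$. Let $U$ be the subVOA generated by $\omega$. Since $c\ge1$, it is the
simple Virasoro VOA $L(c,0)$, with basis
\begin{equation}\label{eq:basis}
L(-n_1)\cdots L(-n_r)\vac,\qquad n_1\ge\cdots\ge n_r\ge2 .
\end{equation}
Thus $V=U\oplus U^\perp$ as Virasoro modules. Let $\pi:V\to U$ be the projection.

\subsection{Casimir vectors}

Let $P=V_2\cap\omega^\perp$ be the space of primary vectors of weight $2$, and let
$a^1,\dots,a^d$ be an orthonormal basis of $P$. Thus $\dim V_2=d+1$. Set
\[
\kappa_n=\sum_{i=1}^d a^i_{3-n}a^i\in V_n .
\]
Up to elements of $U$, these are the Casimir vectors of \cite{Matsuo}.

\begin{lem}\label{lem:casimir}
$(1)$ $\kappa_0=d\vac$ and $L(m)\kappa_n=(n+m-2)\kappa_{n-m}$ for $m\ge1$.

$(2)$ If $n$ is odd, then $\kappa_n$ is a linear combination of
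$L(-1)^j\kappa_{n-j}$, $j\ge1$.

$(3)$ If $v\in V_n$, $w\in V_h$ and $L(1)w=0$, then
\[
(w|o(v)w)=(-1)^{h+n}(v|w_{2h-1-n}w).
\]
In particular, $\tr_P o(v)=(-1)^n(v|\kappa_n)$, where
$\tr_P o(v)$ means $\sum_i(a^i|o(v)a^i)$.
\end{lem}

\begin{proof}
The relation $[L(m),a(k)]=(m-k)a(m+k)$ for $a\in P$ gives (1), and skew-symmetry
gives (2). In (3), the adjoint of $w_{2h-1-n}$ is $(-1)^hw_{n-1}$.
By skew-symmetry, $w_{n-1}v\equiv(-1)^no(v)w$ modulo $L(-1)V$, and $w$ is orthogonal
to $L(-1)V$.
\end{proof}

By (1), the inner products of $\kappa_n$ with the vectors \eqref{eq:basis} are $d$
times universal constants. Hence
\begin{equation}\label{eq:sigma}
\pi(\kappa_n)=d\,\sigma_n,
\end{equation}
where $\sigma_n\in L(c,0)$ depends only on $c$ and $n$.
Also by (1), $\kappa_t\in U$ implies $\kappa_n\in U$ for all $n\le t$.
If $v\in U^\perp\cap V_n$, then $o(v)\omega\in U^\perp$ by skew-symmetry, and so
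\begin{equation}\label{eq:perp}
\tr_{V_2}o(v)=(-1)^n(v|\kappa_n).
\end{equation}
Therefore $\kappa_t\in U$ if and only if $\tr_{V_2}o(v)=\tr_{V_2}o(\pi(v))$ for all
$v$ of weight at most $t$. In this case $V_2$ is called a \emph{conformal $t$-design}
\cite{Hoehn}.

\subsection{Trace functions}

In this subsection $c=24$. Following \cite{Zhu}, let
\[
Y[v,x]=Y(e^{xL(0)}v,e^x-1)=\sum_n v[n]x^{-n-1}.
\]
This is a second VOA structure on $V$. Its weight $k$ subspace $V_{[k]}$ is the
eigenspace of
\[
L[0]=L(0)+\sum_{m\ge1}\frac{(-1)^{m-1}}{m(m+1)}L(m)
\]
with eigenvalue $k$. It is contained in $\bigoplus_{n\le k}V_n$ and projects
isomorphically onto $V_k$. Note that $\pi$ commutes with $L[0]$.

Let $Z(v)=\sum_n\tr_{V_n}o(v)\,q^{n-1}$. Zhu's recursion formulas
\cite[Section 4.3]{Zhu} are
\begin{equation}\label{eq:zhu}
Z(u[0]v)=0,\qquad Z(u[-2]v)=\sum_{l\ge2}G_{2l}\,Z(u[2l-2]v),
\end{equation}
where $G_{2l}$ is a constant multiple of the Eisenstein series $E_{2l}$.
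They are identities of formal $q$-series, and require neither rationality nor
$C_2$-cofiniteness.

By a modular form we mean a weakly holomorphic modular form for
$\mathrm{SL}_2(\Z)$. There are no nonzero cusp forms of weight less than $12$.
So for even $k$ with $0\le k\le10$, there is a unique modular form
$J_k=q^{-1}+\gamma_kq+O(q^2)$ of weight $k$.
Namely, $J_0=j-744$, $J_2=-q\,dJ_0/dq$, and $J_k=E_k\cdot(j+\text{constant})$ for
$k\ge4$. The coefficients $\gamma_k$ are as follows.
\begin{equation}\label{eq:gamma}
\begin{array}{c|cccccc}
k&0&2&4&6&8&10\\ \hline
\gamma_k&196884&-196884&141444&-73764&28404&-8244
\end{array}
\end{equation}
We set $J_k=0$ for odd $k$. The next lemma is well known \cite{DM, Hoehn}.

\begin{lem}\label{lem:modular}
Let $0\le t\le10$. Assume that $Z(v)$ is a modular form of weight $k$ for all
$v\in V_{[k]}$, $k\le t$. Then $Z(v)=(\vac|v)J_k$ for such $v$.
Moreover, $d=196883$ and $\kappa_t\in U$.
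\end{lem}

\begin{proof}
Since $V_1=0$, we have $Z(v)=(\vac|v)q^{-1}+O(q)$. This gives the first assertion,
and $v=\vac$ gives the value of $d$. Since $U^\perp$ is stable under $L[0]$ and
orthogonal to $\vac$, we get $Z(v)=0$ for all $v\in U^\perp$ of weight at most $t$.
Hence $\kappa_t\in U$ by \eqref{eq:perp}.
\end{proof}

If $V$ is rational, $C_2$-cofinite and holomorphic, then the assumption holds with
$t=10$ by \cite{Zhu, DLM}. This applies in particular to $V^\natural$.

\subsection{The uniqueness theorem}

We will use the following theorem. Its proof is partly computer-assisted.

\begin{thm}\label{thm:DJJR}
$($\cite[Theorem 1.1]{DJJR}$)$
A simple, self-contragredient, rational, $C_2$-cofinite, holomorphic VOA of CFT-type
with central charge $24$ and $V_1=0$ is isomorphic to $V^\natural$.
\end{thm}

\section{Zero modes of the Casimir vectors}\label{sec:zero}

Let $x$ be a formal variable and put
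\[
y=e^x-2+e^{-x}=x^2+O(x^4).
\]
We compute the series $\sum_{n\ge0}(e^x-1)^no(\kappa_n)$, first through the modes of
$P$ and then through the Virasoro algebra.

\subsection{Expression by the modes of $P$}

\begin{lem}\label{lem:modes}
For $a\in V_2$, the following identity holds on every weak $V$-module.
\[
\begin{split}
\sum_{n\ge0}(e^x-1)^no(a_{3-n}a)
&=(a|a)+y\,o(a_1a)+y^2a(0)^2\\
&\quad+y^2\sum_{m\ge1}(e^{mx}+e^{-mx})\,a(-m)a(m).
\end{split}
\]
\end{lem}

\begin{proof}
Let $w$ be a vector of the module. By the Jacobi identity, the series
$(z_1-z_2)^4Y(a,z_1)Y(a,z_2)w$ involves only finitely many negative powers of $z_1$
and $z_2$. The substitution $z_1=z_2+z_0$ turns it into $z_0^4Y(Y(a,z_0)a,z_2)w$.
We take the terms of total degree zero and put $z_1=s$, $z_2=1$. This shows that
\[
(s-2+s^{-1})^2\sum_{m\in\Z}s^{-m}a(m)a(-m)w
\]
is a Laurent polynomial in $s$ whose Taylor expansion at $s=1$ is
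$\sum_n(s-1)^no(a_{3-n}a)w$.

We have $a_0a=\frac12L(-1)a_1a$, $a_2a=0$ and $a_3a=(a|a)\vac$. Hence
\[
a(m)a(-m)=a(-m)a(m)+m\,o(a_1a)+\binom{m+1}{3}(a|a).
\]
Insert this for $m\ge1$, and use
\[
(s-2+s^{-1})\sum_{m\ge1}ms^{-m}=1,\qquad
(s-2+s^{-1})^2\sum_{m\ge1}\binom{m+1}{3}s^{-m}=1 .
\]
Putting $s=e^x$ in the resulting Laurent polynomial gives the identity.
\end{proof}

Let $N_m=\sum_ia^i(-m)a^i(m)$. Suppose that $a(m)w=0$ for all $a\in P$ and $m\ge3$.
Since $e^x+e^{-x}=2+y$ and $e^{2x}+e^{-2x}=2+4y+y^2$, the lemma gives
\begin{equation}\label{eq:quartic}
\begin{split}
\sum_{n\ge0}(e^x-1)^no(\kappa_n)w
&=\bigl(d+y\,o(\kappa_2)+y^2(N_0+2N_1+2N_2)\\
&\qquad+y^3(N_1+4N_2)+y^4N_2\bigr)w .
\end{split}
\end{equation}
This applies to $w\in P$. In that case $a(1)w=0$ and $a(2)w=(a|w)\vac$, so that
\begin{equation}\label{eq:onP}
N_1w=0,\qquad N_2w=w\qquad(w\in P).
\end{equation}

\subsection{Expression by the Virasoro algebra}

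In this subsection $c=24$. We recall the description of Zhu's algebra of $U$
\cite{FZ}. For $u\in U_n$ there is a polynomial $\chi_u(h)$ of degree at most $n/2$
such that $o(u)w=\chi_u(L(0))w$ for every primary vector $w$ of a weak module.
If $n$ is even, the coefficient of $h^{n/2}$ in $\chi_u$ is the coefficient of
$L(-2)^{n/2}\vac$ in $u$ with respect to the basis \eqref{eq:basis}. Define
\[
\Gamma(h,x)=196883\sum_{n\ge0}(e^x-1)^n\chi_{\sigma_n}(h)\in\C[h][[x]].
\]
This series does not depend on $V$, so we may calculate it in $V^\natural$.

\begin{lem}\label{lem:g}
We have $\Gamma(h,x)\equiv\sum_{k=0}^5g_k(h)y^k\pmod{x^{11}}$, where $g_k$ is a
polynomial of degree at most $k$ and
\begin{align*}
g_3(h)&=2h(62h^2-217h+187),\\
g_4(h)&=\tfrac16h(h-3)(26h^2-114h+121),\\
g_5(h)&=\tfrac1{60}h(h-2)(h-3)(h-4)(7h-27).
\end{align*}
\end{lem}

\begin{proof}
Let $V=V^\natural$, and let $w\in V_h$ be primary with $(w|w)=1$.
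Such $w$ exist for infinitely many $h$. Indeed, $V^\natural$ is a unitary Virasoro
module and $\dim V^\natural_n$ grows faster than any multiple of the partition
function. We have
\[
Y[w,x]w=y^{-h}\sum_{n\ge0}(e^x-1)^nw_{2h-1-n}w .
\]
Two applications of Lemma \ref{lem:casimir} (3) give
\[
(a|o(w_{2h-1-n}w)a)=(-1)^h(w|o(a_{3-n}a)w),\qquad a\in V_2 .
\]
We sum over the orthonormal basis $a^1,\dots,a^d,\omega/\sqrt{12}$ of $V_2$.
By Lemma \ref{lem:modular}, $\kappa_n=196883\,\sigma_n$ for $n\le10$.
The contribution of $\omega$ is given by Lemma \ref{lem:modes}. Thus, modulo $x^{11}$,
\[
(-1)^hy^h\tr_{V_2}o(Y[w,x]w)\equiv\Gamma(h,x)+1+\frac h6y+\frac{h^2}{12}y^2 .
\]

On the other hand, $w\in V_{[h]}$. So the coefficient of $x^{k-2h}$ in $Y[w,x]w$
belongs to $V_{[k]}$, and its trace is given by Lemma \ref{lem:modular} for $k\le10$.
We have $(\vac|Y[w,x]w)=(-1)^hy^{-h}$.
Writing $(x^2/y)^h=\sum_{j\ge0}b_j(h)x^{2j}$, we obtain
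\begin{equation}\label{eq:Gamma}
\Gamma(h,x)+1+\frac h6y+\frac{h^2}{12}y^2
\equiv\Bigl(\frac y{x^2}\Bigr)^h\sum_{j=0}^5\gamma_{2j}b_j(h)x^{2j}\pmod{x^{11}}.
\end{equation}
The coefficients on both sides are polynomials in $h$, so \eqref{eq:Gamma} holds
identically in $h$. The right hand side is even in $x$, and its coefficient of
$x^{2k}$ has degree at most $k$. We expand it in powers of $y$ by using
\eqref{eq:gamma} and
\[
\log\frac y{x^2}=\frac{x^2}{12}-\frac{x^4}{1440}+\frac{x^6}{90720}
-\frac{x^8}{4838400}+\frac{x^{10}}{239500800}+O(x^{12}).
\]
The result is
\[
196884+32814hy+(2542h^2-2773h)y^2+g_3y^3+g_4y^4+g_5y^5
\]
with $g_3,g_4,g_5$ as stated.
\end{proof}

We now compare the two expressions.

\begin{prop}\label{prop:relations}
Assume that $c=24$, $P\ne0$ and $\kappa_8\in U$. Then $d=196883$.
Let $w$ be a primary vector of a weak $V$-module such that $a(m)w=0$ for all $a\in P$
and $m\ge3$. Then
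\[
(N_1+4N_2)w=g_3(L(0))w,\qquad N_2w=g_4(L(0))w .
\]
If $\kappa_{10}\in U$, then also $g_5(L(0))w=0$.
\end{prop}

\begin{proof}
If $\kappa_t\in U$, then by \eqref{eq:sigma} the left hand side of \eqref{eq:quartic}
is congruent to $(d/196883)\,\Gamma(L(0),x)w$ modulo $x^{t+1}$.
Comparing the coefficients of $y^k$ for $2k\le t$, we obtain the asserted equations
with $g_k$ replaced by $(d/196883)g_k$. Take $0\ne w\in P$.
Then \eqref{eq:onP} and $g_4(2)=1$ show that $d=196883$.
\end{proof}

\begin{rmk}
The primary vectors of $V^\natural$ of weight $2$, $3$ and $4$ satisfy the assumption
on $w$. They force $g_3(2)=4$, $g_4(2)=1$ and $g_4(3)=g_5(2)=g_5(3)=g_5(4)=0$.
This gives a check on the calculation in Lemma \ref{lem:g}.
\end{rmk}

\section{Conformal $8$-designs}\label{sec:design}

In the following three lemmas we assume that $c=24$, $P\ne0$ and $\kappa_8\in U$.
Recall that $C_2(V)$ is the span of the vectors $u_{-2}v$.
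It contains $L(-1)V$, and it contains $a(-m)V$ for $a\in V_2$ and $m\ge3$.

\begin{lem}\label{lem:ten}
$\kappa_{10}\in U$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:casimir} (1) and (2), $\kappa_n\in U$ for $n\le9$.
Hence $\xi=\kappa_{10}-\pi(\kappa_{10})$ is a primary vector of weight $10$.

Let $v\in V_{[k]}$ with $k\le10$. Then $\pi(v)\in U\cap V_{[k]}$.
Since $d=196883$, the traces of $o(\pi(v))$ on the subspaces of weight $0$, $1$ and
$2$ are the same in $V$ as in $V^\natural$.
By Lemma \ref{lem:modular} for $V^\natural$ and \eqref{eq:perp} for $v-\pi(v)$,
\begin{equation}\label{eq:defect}
Z(v)=(\vac|v)J_k+(v|\xi)q+O(q^2).
\end{equation}
Note that $(v|\xi)=0$ if $k\le9$.

Now let $v\in V_{[10]}$ be of the form $u[0]u'$ or $u[-2]u'$, where $u$ and $u'$ are
homogeneous for $L[0]$. By \eqref{eq:zhu}, and by \eqref{eq:defect} in lower weights,
$Z(v)=F+O(q^2)$ for a modular form $F$ of weight $10$. Then
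\[
F-(\vac|v)J_{10}=(v|\xi)q+O(q^2)
\]
is a cusp form of weight $10$. Hence $(v|\xi)=0$.
Taking the components of highest $L(0)$-weight, we see that $\xi$ is orthogonal to
$u_0u'$ and $u_{-2}u'$ for all $u,u'\in V$.

It follows that $a(m)\xi=0$ for $a\in P$ whenever $m=1$ or $m\ge3$.
Thus $N_1\xi=0$, and Proposition \ref{prop:relations} gives
$g_3(10)\xi=4g_4(10)\xi$.
Since $g_3(10)=84340$ and $4g_4(10)=73780$, we have $\xi=0$.
\end{proof}

\begin{lem}\label{lem:C2}
$V$ is $C_2$-cofinite.
\end{lem}

\begin{proof}
Let $n\ge5$, and let $w\in V_n$ be orthogonal to $C_2(V)+L(-2)V$.
Then $w$ is primary and $a(m)w=0$ for $a\in P$ and $m\ge3$.
By Lemma \ref{lem:ten} and Proposition \ref{prop:relations}, $g_5(n)w=0$.
Since $g_5(n)\ne0$, we get $w=0$. The form is nondegenerate on $V_n$, so
\begin{equation}\label{eq:span}
V_n\subset C_2(V)+L(-2)V_{n-2}\qquad(n\ge5).
\end{equation}

Next, $\kappa_6=\sum_ia^i_{-3}a^i$ belongs to $C_2(V)$, and it is equal to
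$196883\,\sigma_6$. Its coefficient of $L(-2)^3\vac$ is the coefficient of $h^3x^6$
in $\Gamma(h,x)$, which is $124$ by Lemma \ref{lem:g}.
The other vectors \eqref{eq:basis} of weight $6$ lie in $C_2(V)$.
Hence the image $\bar\omega$ of $\omega$ in the commutative algebra $V/C_2(V)$
satisfies $\bar\omega^3=0$. By \eqref{eq:span}, this algebra is generated as a
$\C[\bar\omega]$-module by the image of $\bigoplus_{n\le4}V_n$.
Therefore it is finite dimensional.
\end{proof}

\begin{lem}\label{lem:holomorphic}
Every admissible $V$-module is a direct sum of copies of $V$.
\end{lem}

\begin{proof}
First, let $w$ be a vector of lowest degree in an admissible module.
Then $w$ is primary and $a(m)w=0$ for $a\in P$ and $m\ge1$.
By Proposition \ref{prop:relations}, $g_3(L(0))w=g_4(L(0))w=0$.
The quadratic factor of $g_3$ has discriminant $713$, so it is irreducible over $\Q$,
and it does not divide $g_4$. Thus the greatest common divisor of $g_3$ and $g_4$ is
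$h$, and $L(0)w=0$.

Put $w'=L(-1)w$. For $a\in V_2$ and $m\ge1$ we have $a(m)w'=(m+1)a(m-1)w$.
Hence $w'$ is primary, $L(0)w'=w'$, and $a(m)w'=0$ for $m\ge2$.
Proposition \ref{prop:relations} now gives
\[
0=N_2w'=g_4(1)w'=-11w'.
\]
Thus $L(-1)w=0$.

Let $M$ be an admissible module, and let $M^0$ be the graded submodule generated by
the kernel of $L(-1)$. If $L(-1)w=0$, then $v\mapsto v_{-1}w$ is a module homomorphism
from $V$ to $M$ \cite{Li}. So $M^0$ is a direct sum of copies of $V$.
Suppose that $M\ne M^0$. By the above argument for $M/M^0$, there is $w\notin M^0$
such that $L(0)w$ and $L(-1)w$ lie in $M^0$.
After subtracting an element of $M^0$ from $w$, we may assume that $L(0)w$ lies in the
weight zero subspace of $M^0$. Then $L(-1)L(0)w=0$, so $L(-1)w\in M^0$ has weight $1$.
Since $V_1=0$, we get $L(-1)w=0$. This contradicts $w\notin M^0$.
\end{proof}

Combining these lemmas, we arrive at the following theorem.

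\begin{thm}\label{thm:regular}
Let $V$ be a simple VOA of CFT-type with central charge $24$ and $V_1=0$.
If $\dim V_2>1$ and $V_2$ is a conformal $8$-design, then $V$ is rational,
$C_2$-cofinite and holomorphic.
\end{thm}

We can now prove the first characterization.

\begin{thm}\label{thm:design}
Let $V$ be a simple VOA of CFT-type with central charge $24$ and $V_1=0$.
Then the following conditions are equivalent.

$(1)$ $V\cong V^\natural$.

$(2)$ $Z(v)$ is a modular form of weight $k$ for all $v\in V_{[k]}$ with $k\le8$.

$(3)$ $\dim V_2>1$ and $V_2$ is a conformal $8$-design, that is,
$\sum_ia^i_{-5}a^i$ lies in the subVOA generated by $\omega$.
\end{thm}

\begin{proof}
Zhu's theorem shows that (1) implies (2), and Lemma \ref{lem:modular} shows that (2)
implies (3). By Theorems \ref{thm:regular} and \ref{thm:DJJR}, (3) implies (1).
\end{proof}

\section{Unitary vertex operator algebras}\label{sec:unitary}

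In this section $V$ is unitary \cite{DL}. That is, it has a real form $V_\R$
containing $\omega$ on which the invariant form is positive definite.
The VOA $V^\natural$ is unitary \cite{FLM, DL}.
We choose the basis $a^i$ in $V_\R$, work in $V_\R$, and write $\|v\|^2=(v|v)$.

Consider the series
\[
F_V=\sum_{n\ge0}(1-e^x)^n\|\kappa_n\|^2=\sum_{n\ge0}(e^x-1)^n\tr_Po(\kappa_n),
\]
where the second equality is Lemma \ref{lem:casimir} (3).
By \eqref{eq:quartic} and \eqref{eq:onP},
\begin{equation}\label{eq:F}
F_V=d\,y^4+4d\,y^3+(\text{a polynomial in $y$ of degree at most $2$}).
\end{equation}
Let $\Pi$ be the orthogonal projection onto the kernel of $L(1)$, and put
$\lambda_k=\Pi\kappa_k$.

\begin{lem}\label{lem:sl2}
$4d=\frac1{70}\|\lambda_2\|^2-\frac29\|\lambda_4\|^2+\|\lambda_6\|^2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:casimir} (2), $\lambda_k=0$ for odd $k$.
Write $(k)_j=k(k+1)\cdots(k+j-1)$. The relation $L(1)\kappa_n=(n-1)\kappa_{n-1}$
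gives, by induction on $n\ge1$, the orthogonal decomposition
\[
\kappa_n=\sum_{k\ge2,\ k+j=n}\frac{(k)_j}{j!\,(2k)_j}L(-1)^j\lambda_k .
\]
Moreover, $\|L(-1)^j\lambda_k\|^2=j!\,(2k)_j\|\lambda_k\|^2$.
With $z=1-e^x$, we therefore have
\[
F_V=d^2+\sum_{k\ge2}\|\lambda_k\|^2K_k,\qquad
K_k=\sum_{j\ge0}\frac{((k)_j)^2}{j!\,(2k)_j}z^{k+j}.
\]
Since $y=z^2/(1-z)$, we find modulo $z^7$ that
\[
K_2\equiv y-\tfrac1{10}y^2+\tfrac1{70}y^3,\qquad
K_4\equiv y^2-\tfrac29y^3,\qquad K_6\equiv y^3 .
\]
Now compare the coefficient of $y^3$ with \eqref{eq:F}.
\end{proof}

The negative term in Lemma \ref{lem:sl2} is absorbed when we decompose further under
the Virasoro algebra. For $k\ge2$, let $v^{(k)}$ be the orthogonal projection of
$\kappa_k$ onto the space of primary vectors of weight $k$. Put
\[
D(c)=\frac{(2c-1)(5c+22)(7c+68)}{2(c^2-55c+748)} .
\]

\begin{prop}\label{prop:squares}
If $1\le c\le24$, then
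\[
\begin{split}
4d\Bigl(1-\frac d{D(c)}\Bigr)
&=\frac{c\,(5c^2-572c+11220)}{2(c+15)(5c+44)(35c-34)}\|v^{(2)}\|^2\\
&\quad+\frac{2(40-c)}{9(c+24)}\|v^{(4)}\|^2+\|v^{(6)}\|^2 .
\end{split}
\]
\end{prop}

\begin{proof}
The space $V_\R$ is an orthogonal sum of highest weight Virasoro modules.
By Lemma \ref{lem:casimir} (1), if a primary vector of weight $k$ is orthogonal to
$\kappa_k$, then all its descendants are orthogonal to every $\kappa_n$.
Moreover, $v^{(k)}=0$ for odd $k$. Hence $\kappa_n$ and $\lambda_n$ for $n\le6$ lie in
the orthogonal sum of $U$ and the Virasoro modules generated by $v^{(2)}$, $v^{(4)}$
and $v^{(6)}$.

Let $u=\pi(\kappa_2)=(4d/c)\omega$, so that $\|u\|^2=8d^2/c$.
The components of $\lambda_n$ in these four modules are computed in
Lemma \ref{lem:app}. We obtain
\begin{align*}
\|\lambda_2\|^2&=\|u\|^2+\|v^{(2)}\|^2,\\
\|\lambda_4\|^2&=\frac{121}{5(5c+22)}\|u\|^2+\frac{242}{5(5c+44)}\|v^{(2)}\|^2
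+\|v^{(4)}\|^2,\\
\|\lambda_6\|^2&=\alpha\|u\|^2+\beta\|v^{(2)}\|^2
+\frac{128}{9(c+24)}\|v^{(4)}\|^2+\|v^{(6)}\|^2,
\end{align*}
where
\begin{equation}\label{eq:alphabeta}
\begin{split}
\alpha&=\frac{841c^2+177162c-43384}{126(2c-1)(5c+22)(7c+68)},\\
\beta&=\frac{4205c^2+1337966c-650760}{126(c+15)(5c+44)(35c-34)}.
\end{split}
\end{equation}
Substitute these in Lemma \ref{lem:sl2}. The coefficient of $\|u\|^2$ is
\[
\frac1{70}-\frac{242}{45(5c+22)}+\alpha=\frac{c}{2D(c)},
\]
so $u$ contributes $4d^2/D(c)$. The coefficients of $\|v^{(2)}\|^2$ and
$\|v^{(4)}\|^2$ are
\[
\frac1{70}-\frac{484}{45(5c+44)}+\beta\qquad\text{and}\qquad
-\frac29+\frac{128}{9(c+24)},
\]
which simplify to the stated expressions.
\end{proof}

For $1\le c\le24$, the number $D(c)$ and the three coefficients on the right hand side
are positive. Furthermore, $v^{(2)}=v^{(4)}=v^{(6)}=0$ if and only if $\kappa_6\in U$.
This proves the following bound.

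\begin{thm}\label{thm:bound}
Let $V$ be a simple unitary VOA of CFT-type with $V_1=0$ and central charge
$1\le c\le24$. Then
\[
\dim V_2\le1+\frac{(2c-1)(5c+22)(7c+68)}{2(c^2-55c+748)} .
\]
Equality holds if and only if $\dim V_2>1$ and $V_2$ is a conformal $6$-design.
\end{thm}

\begin{rmk}
That a conformal $6$-design has this dimension is due to Matsuo \cite{Matsuo}; see
also \cite{Hoehn, Tuite}. The new assertions are the inequality and the converse.
For $c=8$, $16$, $47/2$ and $24$, the bound is $156$, $2296$, $96256$ and $196884$.
It is attained by $V_{\sqrt2E_8}^+$, by $V_{BW_{16}}^+$, by the even part of the
shorter Moonshine module, and by $V^\natural$, respectively (cf.~\cite{Hoehn}).
\end{rmk}

Finally, we prove the second characterization.

\begin{thm}\label{thm:unitary}
Let $V$ be a simple unitary VOA of CFT-type with $V_1=0$ and central charge $c\le24$.
Then $\dim V_2\le196884$, and equality holds if and only if $V\cong V^\natural$.
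\end{thm}

\begin{proof}
The function $D(c)$ is strictly increasing on $[1,24]$ and $D(24)=196883$.
So for $c\ge1$ the inequality follows from Theorem \ref{thm:bound}, and it is strict
unless $c=24$. If $c<1$, then $c=2\|\omega\|^2\ge0$, and strict inequality follows by
applying Theorem \ref{thm:bound} to $V\otimes L(1,0)$.

Suppose that $c=24$ and $d=196883$. Then $\kappa_6\in U$ by Theorem \ref{thm:bound},
and $\kappa_7\in U$ by Lemma \ref{lem:casimir} (2).
By \eqref{eq:sigma}, the numbers $\|\kappa_n\|^2$ for $n\le7$ and
$\|\pi(\kappa_8)\|^2$ are the same in $V$ as in $V^\natural$.
In $V^\natural$ we have $\kappa_8\in U$. Hence
\[
F_V-F_{V^\natural}=\|\kappa_8-\pi(\kappa_8)\|^2x^8+O(x^9).
\]
By \eqref{eq:F}, the left hand side is a polynomial in $y$ of degree at most $2$.
Since it is divisible by $x^8$, it is zero. Thus $\kappa_8\in U$, and
$V\cong V^\natural$ by Theorem \ref{thm:design}. The converse is clear.
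\end{proof}

\begin{rmk}
Unitarity cannot be omitted from Theorem \ref{thm:unitary}. For every $N\ge1$, the
simple VOA $L(24/N,0)^{\otimes N}$ has central charge $24$, no weight one vectors and
a weight two subspace of dimension $N$.
The example $V^\natural\otimes L(1/2,0)$ shows that a bound on $c$ is needed.
The example $L(24,0)$ shows that $\dim V_2>1$ is needed in
Theorem \ref{thm:design} (3).
\end{rmk}

\begin{rmk}\label{rmk:open}
Let $V$ have central charge $24$ and $V_1=0$, and suppose only that $V$ is its unique
irreducible module. The conjecture of \cite{FLM} is that $V\cong V^\natural$.
This is known if $V$ is $C_2$-cofinite \cite[Corollary 15.5]{DJJR}.
Hence it is also known if $V$ is rational and either finitely strongly generated
\cite{PreA} or unitary \cite{PreB}.
Theorem \ref{thm:design} reduces the general case to showing that $P\ne0$ and
$\kappa_8\in U$. We have not been able to deduce this from the hypothesis on modules
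alone.
\end{rmk}

\appendix
\section{Inner products of quasi-primary vectors}\label{sec:app}

We use the notation of Section \ref{sec:unitary}, with $c\ge1$.
Let $v\in V_\R$ be a unit vector of weight $k$ which is primary or a multiple of
$\omega$. Let $\lambda_n^v$ be the orthogonal projection of $\lambda_n$ onto the
Virasoro module generated by $v$.

\begin{lem}\label{lem:app}
We have $\|\lambda_n^v\|^2=\mu\,(\kappa_k|v)^2$, where $\mu$ is as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
&v\in\R\omega&v\text{ primary},\ k=2&v\text{ primary},\ k=4\\ \hline
n=4&\frac{121}{5(5c+22)}&\frac{242}{5(5c+44)}&1\\
n=6&\alpha&\beta&\frac{128}{9(c+24)}
\end{array}
\]
Here $\alpha$ and $\beta$ are given by \eqref{eq:alphabeta}.
\end{lem}

\begin{proof}
For $w,w'$ of weight $n\ge2$, the extremal projector of $\mathfrak{sl}_2$ gives
\begin{equation}\label{eq:projector}
(\Pi w|\Pi w')=\sum_{j=0}^{n-2}\frac{(-1)^j(2n-2-j)!}{j!\,(2n-2)!}
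\bigl(L(1)^jw\big|L(1)^jw'\bigr).
\end{equation}
All inner products with $\kappa_n$ are found from Lemma \ref{lem:casimir} (1).

In the module generated by $v$, the kernel of $L(1)$ in weight $k+2$ is spanned by
$w=\Pi L(-2)v$. In the three columns of the table, \eqref{eq:projector} gives
respectively
\[
\|w\|^2=c+\tfrac{22}5,\quad\tfrac c2+\tfrac{22}5,\quad\tfrac c2+12,
\]
and $(\kappa_{k+2}|w)$ is $(\kappa_k|v)$ times $\frac{11}5$, $\frac{11}5$, $\frac83$.
This gives the entries with $n=k+2$. The entry with $n=k$ is clear.

It remains to treat $k=2$ and $n=6$. The kernel of $L(1)$ in weight $6$ is spanned by
$\Pi A$ and $\Pi B$, where $A=L(-4)v$ and $B=L(-2)^2v$. In both cases we have
\[
\begin{array}{c|c|c|c}
j&L(1)^jA&L(1)^jB&L(1)^j\kappa_6\\ \hline
1&5L(-3)v&6L(-1)L(-2)v-3L(-3)v&5\kappa_5\\
2&20L(-2)v&36L(-2)v+18L(-1)^2v&20\kappa_4\\
3&60L(-1)v&288L(-1)v&60\kappa_3\\
4&240v&1152v&120\kappa_2
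\end{array}
\]
With $\nu=\|L(-2)v\|^2$, the inner products needed are
\begin{gather*}
\|L(-1)v\|^2=4,\qquad\|L(-1)^2v\|^2=40,\qquad(L(-2)v|L(-1)^2v)=12,\\
\|L(-3)v\|^2=2c+12,\qquad(L(-3)v|L(-1)L(-2)v)=4\nu,\\
\|L(-1)L(-2)v\|^2=8\nu+36,\qquad\|A\|^2=5c+16,
\end{gather*}
and
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
&\nu&(A|B)&\|B\|^2\\ \hline
v\in\R\omega&c+8&9c+48&\frac32(c+8)(c+16)\\
v\text{ primary}&\frac c2+8&3c+48&\frac12(c+16)(c+24)
\end{array}
\]
By \eqref{eq:projector}, the Gram matrix $G$ of $\Pi A$ and $\Pi B$ is respectively
\[
\renewcommand{\arraystretch}{1.3}
\begin{pmatrix}
\frac{20}9c+\frac{58}{63}&4c+\frac{86}7\\
4c+\frac{86}7&\frac32c^2+27c+\frac{606}7
\end{pmatrix},\qquad
\begin{pmatrix}
\frac{10}9c+\frac{58}{63}&2c+\frac{86}7\\
2c+\frac{86}7&\frac12c^2+\frac{73}5c+\frac{606}7
\end{pmatrix}.
\]
The determinants are
\[
\tfrac1{21}(2c-1)(5c+22)(7c+68),\qquad\tfrac1{315}(c+15)(5c+44)(35c-34),
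\]
and both are positive for $c\ge1$. In both cases,
\[
\bigl((\kappa_6|\Pi A),(\kappa_6|\Pi B)\bigr)=(\kappa_2|v)\,r,\qquad
r=\bigl(\tfrac{29}{63},\tfrac{43}7\bigr).
\]
Hence $\mu=rG^{-1}r^{\mathsf T}$, which equals $\alpha$ and $\beta$, respectively.
\end{proof}

\end{document}
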